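\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Da}{|D|^{\alpha}}
\newcommand{\Dh}{|D|^{\frac\alpha2}}
\newcommand{\Ha}{H^{\frac\alpha2}}
\newcommand{\px}{\partial_x}
\newcommand{\py}{\partial_y}
\newcommand{\e}{\varepsilon}
\newcommand{\tf}{\tilde f}
\allowdisplaybreaks

\begin{document}

\title{Global solutions of negative energy and the sharp condition for finite time blow up for the $L^2$ critical gKdV and dispersion generalized Benjamin-Ono equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the equations $u_t-\px\Da u+\px(|u|^{2\alpha}u)=0$ with $\alpha=2$ (critical gKdV) or $\alpha$ near $2$, solutions of negative energy and slightly supercritical mass are known to blow up in finite or infinite time. We show that the second case does occur. For every $1<\alpha\le2$, we construct solutions of negative energy, with mass arbitrarily close to that of the ground state, which exist for all positive times.

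The construction is optimal in two respects for $\alpha=2$, for $\alpha$ near $2$, and whenever the linear Liouville property holds. First, the possible power rates $t^\nu$ of growth of the energy norm are exactly those with $\nu>\frac{\alpha}{2(\alpha-1)}$. Second, the condition $\int_{x>0}x^mu_0^2<\infty$ forces finite time blow up if and only if $m>1-\frac1\alpha$.

\medskip\centerline{\bf R\'esum\'e}\smallskip
Pour $1<\alpha\le2$, nous construisons des solutions d'\'energie n\'egative, proches des solitons, qui existent pour tout temps positif. Pour $\alpha=2$ ou $\alpha$ voisin de $2$, nous d\'eterminons leurs taux de croissance polynomiaux, ainsi que la d\'ecroissance optimale de la donn\'ee qui entra\^ine l'explosion en temps fini.
\end{abstract}

\section{Introduction}

This paper concerns real solutions of
\begin{equation}\label{eq}
u_t-\px\Da u+\px g(u)=0,\qquad g(u)=|u|^{2\alpha}u,\qquad 1<\alpha\le2,
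\end{equation}
where $\Da$ has symbol $|\xi|^\alpha$. The case $\alpha=2$ is the critical (gKdV) equation $u_t+(u_{xx}+u^5)_x=0$. The Cauchy problem is locally well-posed in $\Ha$ by \cite{KPV,KMR}. The flow preserves the mass $\int u^2$ and the energy
$$E(u)=\frac12\int|\Dh u|^2-\int G(u),\qquad G(u)=\frac{|u|^{2\alpha+2}}{2\alpha+2}.$$
The equation is invariant under $(t,x)\mapsto(-t,-x)$ and under the scaling $u\mapsto\lambda^{\frac12}u(\lambda^{1+\alpha}t,\lambda x)$. Let $Q$ be the ground state of $\Da Q+Q=g(Q)$. Solutions with less mass than $Q$ are global and bounded. We are interested in data such that
\begin{equation}\label{neg}
E(u_0)<0,\qquad\int u_0^2\le\int Q^2+\beta_0,
\end{equation}
with $\beta_0>0$ small.

Merle \cite{Me} proved for $\alpha=2$ that \eqref{neg} implies blow up \emph{in finite or infinite time}. Kenig, Martel and Robbiano \cite{KMR} obtained the same alternative for $\alpha$ close to $2$. For $\alpha=2$, the time was shown to be finite under strong decay on the right. Martel and Merle \cite{MM02} assume $\int_x^\infty u_0^2\le Cx^{-6}$, and Martel, Merle and Rapha\"el \cite{MMR1} use the weight $x^{10}$. One may expect such assumptions to be technical. Indeed, for the $L^2$ critical Schr\"odinger equation on the line, negative energy alone forces blow up in finite time \cite{OT}. We prove that this fails for \eqref{eq}, and we find the exact amount of decay which is needed. Throughout,
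$$q=\frac{\alpha}{2\alpha-1}\in\Big[\frac23,1\Big),\qquad\nu_c=\frac{\alpha}{2(\alpha-1)}.$$

\subsection{Global solutions of negative energy}

\begin{definition}
A smooth positive function $\mu$, defined near $+\infty$, is \emph{admissible} if
$$|\mu^{(j)}(x)|\le C_jx^{-j}\mu(x)\ \text{ for all }j,\qquad \frac{x\mu'(x)}{\mu(x)}\to-\theta\ \text{ with }q<\theta\le1,\qquad\int^{\infty}\mu=\infty.$$
We then fix a solution $X(t)$ of $X'=1/\mu(X)$. It is defined for all large $t$ and tends to $+\infty$.
\end{definition}

\begin{theorem}[Infinite time blow up with negative energy]\label{TH1}
Let $1<\alpha\le2$, $\beta_0>0$, and let $\mu$ be admissible. There is a solution $u\in C([t_0,+\infty),\Ha)$ of \eqref{eq} such that $u(t_0)$ satisfies \eqref{neg} and
\begin{gather}
\|\Dh u(t)\|_{L^2}^2\sim X'(t)\,\|\Dh Q\|_{L^2}^2\quad\text{as }t\to+\infty,\label{rate}\\
\Big(\frac1x\int_x^\infty u^2(t_0)\Big)^q\le C\mu(x)\quad\text{for large }x.\label{tail}
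\end{gather}
\end{theorem}

No spectral assumption is made here. The choice $\mu=x^{-\theta}$, $q<\theta<1$, gives $\|\Dh u(t)\|_{L^2}\sim ct^\nu$ for any $\nu>\nu_c$. The choice $\mu=1/x$ gives exponential growth. For $\mu=1/(x\log x)$, estimate \eqref{tail} yields $\int_0^\infty x^{1-\frac1\alpha}u^2(t_0)<\infty$.

\subsection{The sharp condition for finite time blow up}

Let $L=\Da+1-g'(Q)$. As in \cite{KMR}, the \emph{linear Liouville property} is the following statement: if $w_t=\px Lw$ on $\RR^2$, $\sup_t\|w(t)\|_{\Ha}<\infty$ and $\sup_t\int_{|x|>B}w^2\to0$ as $B\to\infty$, then $w$ is a constant multiple of $Q'$. It holds for $\alpha=2$ by \cite{MM00}, and for $\alpha$ in an interval $(\alpha_0,2)$ by \cite[Proposition 2]{KMR}.

\begin{theorem}[Minimal growth and finite time blow up]\label{TH2}
Let $\alpha_0<\alpha\le2$, or more generally let $\alpha\in(1,2]$ be such that the linear Liouville property holds. There is $\beta_0>0$ with the following property. Let $u_0\in\Ha$ satisfy \eqref{neg}, and let $[0,T)$ be the maximal forward interval of existence of the solution. Then
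\begin{itemize}
\item[\rm(i)] $\displaystyle\int_0^T\|\Dh u(t)\|_{L^2}^{-1/\nu_c}\,dt<\infty$;
\item[\rm(ii)] $T<\infty$ provided that
\begin{equation}\label{crit}
\int_1^\infty\Big(\frac1x\int_x^\infty u_0^2\Big)^q\,dx<\infty.
\end{equation}
\end{itemize}
\end{theorem}

The two theorems match. By \eqref{tail}, the integrand in \eqref{crit} cannot be allowed to be $O(\mu)$ for any admissible $\mu$. In particular, for the critical (gKdV) equation and in the class \eqref{neg}:
\begin{itemize}
\item there is a global solution with $\|u_x(t)\|_{L^2}\sim ct^\nu$ if and only if $\nu>1$;
\item the condition $\int_0^\infty x^mu_0^2<\infty$ forces finite time blow up if and only if $m>\frac12$.
\end{itemize}
Infinite time blow up for (gKdV), at all rates $t^\nu$ with $\nu>0$, was obtained in \cite{MMR3}. These solutions are not shown there to have negative energy, and by Theorem \ref{TH2} they cannot when $\nu\le1$.

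\medskip

Here is the formal mechanism. A soliton of width $\lambda$ and energy $-1$, located at $\rho$ on a background $f$, obeys
$$\frac{d\lambda^{1/2}}{d\rho}\approx c\Big(f(\rho)\int Q-2\alpha\lambda^{\alpha-\frac12}\Big),\qquad\frac{dt}{d\rho}\approx\lambda^\alpha,\qquad c>0.$$
Negative energy concentrates the soliton and a positive background dilates it. The two effects balance when $\lambda^\alpha\approx Cf^{2q}$, and the life span is then comparable to $\int f^{2q}$. Since $q<1$, this integral may diverge for $f\in L^2$. For $\alpha=1$ one would have $q=1$, and the mechanism disappears.

Several ingredients of the proofs come from earlier work.
\begin{itemize}
\item Driving a soliton by a tail is an idea of \cite{MMR3}; see also \cite{Ma,MP26}. Construction by compactness from the singular time goes back to \cite{Me90}. The use of a localized virial term as a correction is due to Rapha\"el and Szeftel \cite{RS}; see \cite{MP17} for the modified Benjamin-Ono equation. The functional $\mathcal J$ below is a variant of one in \cite{MM02}, and Section 3 uses the scaling vector field as in \cite{HN}. What is new in Theorem \ref{TH1} is the balanced regime, together with a Lyapunov functional for it which needs neither a refined profile nor a coercive virial form.
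\item Theorem \ref{TH2} rests on an integrated local decay estimate which is valid in the whole energy space and uniform in the scale (Proposition \ref{PR:loc}). Pairing a large scale virial estimate with a smoothing estimate is a known strategy, see for instance \cite{CDM}. Here the second estimate is replaced by a compactness argument at a single time frequency. The commutator and monotonicity estimates are those of \cite{KMR}.
\end{itemize}

\subsection{Plan of the paper}

Section 2 contains the tools common to both theorems. Section 3 describes the background, and Section 4 proves Theorem \ref{TH1}. Section 5 is devoted to local decay, and Section 6 proves Theorem~\ref{TH2}.

\section{Ground state, modulation and a virial estimate}

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of $L^2$, and
$$\Lambda=\tfrac12+y\py,\qquad V=g'(Q),\qquad c_Q=\int Q=\int g(Q),\qquad\|\e\|_*=\|\langle y\rangle^{-\frac{1+\alpha}2}\e\|.$$
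Note that $g\in C^3$ and $\Ha\subset L^\infty$.

\subsection{Known results}

We use the following facts. The normalization of \cite{KMR} differs from ours by a constant factor in~$u$.

\smallskip\noindent\emph{Cauchy problem} (\cite{KPV}, \cite[Section 2]{KMR}). Solutions are obtained by contraction, on a time depending only on $\|u_0\|_{\Ha}$. Hence they depend on the data in a locally Lipschitz way, and the regularity $H^{2+\frac\alpha2}$ persists. The flow is weakly continuous in $\Ha$. Differential identities are computed for $H^{2+\frac\alpha2}$ solutions, and extend in integrated form to $\Ha$ solutions.

\smallskip\noindent\emph{Ground state} (\cite[Proposition 1]{KMR}, \cite{FL}). The function $Q$ is even, positive and unique, $E(Q)=0$, and $|Q^{(j)}|\lesssim\langle y\rangle^{-1-\alpha-j}$ for $j\le2$. Moreover,
\begin{equation}\label{L}
\ker L=\RR Q',\qquad L\Lambda Q=-\alpha Q,\qquad(Q,\Lambda Q)=0,\qquad L\ge0\ \text{ on }Q^\perp.
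\end{equation}

\smallskip\noindent\emph{Commutators.} For $A\ge1$, set
$$\varphi(y)=\int_0^y\langle y'\rangle^{-1-\alpha}dy',\qquad\varphi_A(y)=A\varphi(y/A),\qquad\e_A=\e\sqrt{\varphi_A'}.$$
After scaling, \cite[Lemmas 6 and 7]{KMR} give
\begin{equation}\label{kmr}
2(\varphi_A\e,\py\Da\e)\le-(\alpha+1)\|\Dh\e_A\|^2+CA^{-\alpha}\|\e_A\|^2.
\end{equation}
We also need a rougher bound. If $\chi'\in C_0^\infty$, $Y\ge1$ and $r\in\RR$, then
\begin{equation}\label{com}
\big\|[\chi(\cdot/Y),\px\Da]z\big\|_{H^r}\le CY^{-1}\|z\|_{H^{r+\alpha}}.
\end{equation}
This follows from $|\xi|\xi|^\alpha-\xi'|\xi'|^\alpha|\lesssim|\xi-\xi'|\langle\xi-\xi'\rangle^\alpha\langle\xi'\rangle^\alpha$ and Young's inequality.

\subsection{Modulation}

Let $Z$ be either $Q'$ or $y\Lambda Q$. In both cases $Z$ is odd and $(Z,Q')>0$. Let $v$ solve \eqref{eq}, possibly with a source term, and stay close to $Q$ up to scaling and translation. The implicit function theorem gives $C^1$ parameters $\lambda>0$ and $\rho$ such that
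\begin{equation}\label{dec}
v(t,x)=\lambda^{-\frac12}w(y),\qquad y=\frac{x-\rho}\lambda,\qquad w=Q+\e,\qquad(\e,\Lambda Q)=(\e,Z)=0.
\end{equation}
Put $ds=\lambda^{-1-\alpha}dt$, $a=\lambda_s/\lambda$ and $b=\rho_s/\lambda-1$. If $F$ is the rescaled source, then
\begin{equation}\label{eps}
\e_s=\py(L\e-R)+a\Lambda w+bw_y+F,\qquad R=g(Q+\e)-g(Q)-V\e=O(\e^2).
\end{equation}
We pair \eqref{eps} with $\Lambda Q$ and $Z$, and use the identities
$$LQ''=V'Q',\quad L(\Lambda Q)'=-\alpha Q'+V'\Lambda Q,\quad L(y\Lambda Q)'=\alpha\Da\Lambda Q-\alpha(yQ)'+yV'\Lambda Q.$$
For $\|\e\|_{\Ha}$ small, this gives
\begin{equation}\label{ab}
|a|+|b|\lesssim\begin{cases}\|\e\|+\|F_1\|+\|F_2\|&\text{if }F=\py F_1+F_2,\\ \|\e\|_*&\text{if }F=0\text{ and }Z=Q'.\end{cases}
\end{equation}
By \eqref{L}, the form $(L\cdot,\cdot)$ vanishes in $Q^\perp$ only on the span of $\Lambda Q$ and $Q'$. The usual compactness argument therefore yields, under the orthogonality conditions \eqref{dec},
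\begin{equation}\label{coer}
(L\e,\e)\ge c\|\e\|_{\Ha}^2-C(\e,Q)^2.
\end{equation}

\subsection{A virial estimate}

\begin{lemma}\label{LE:vir}
Let $\delta=\|\e\|_{\Ha}\le1$, $P=\int\varphi_A\e^2$ and
$$\mathcal V_A=(\alpha+1)\|\Dh\e_A\|^2+\int(1-V)\e_A^2+\int\varphi_AV'\e^2.$$
For constant $A\ge1$, and with $C$ independent of $A$,
\begin{equation}\label{vir}
P_s\le-\mathcal V_A+2(\varphi_A\e,a\Lambda Q+bQ'+F)-a\int y\e_A^2+C(A^{-1}+\delta+|b|)\|\e_A\|^2.
\end{equation}
If instead $A\lambda$ is constant, then $A(P/A)_s$ satisfies the same bound without the term $a\int y\e_A^2$.
\end{lemma}

\begin{proof}
Since $y\varphi_A'$ is bounded, $P$ is differentiable, as one sees by writing it in the variable $x$. Multiply \eqref{eps} by $2\varphi_A\e$. The terms $a\Lambda\e$ and $b\e_y$ give $-a\int y\e_A^2$ and $-b\|\e_A\|^2$. By \eqref{kmr}, the term $\py L\e$ gives at most $-\mathcal V_A+CA^{-1}\|\e_A\|^2$.

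For any function $\Theta(y,e)$, with $\Xi=\int_0^e\Theta\,de'$, we have
\begin{equation}\label{ibp}
\int\varphi_A\e\,\frac d{dy}\big[\Theta(y,\e)\big]=\int\varphi_A\,(\py\Xi)(y,\e)-\int\varphi_A'\,(\e\Theta-\Xi)(y,\e).
\end{equation}
For $\Theta=R$, this is $O\big(\int(|\varphi_AQ'|+\varphi_A')|\e|^3\big)=O(\delta\|\e_A\|^2)$, because $|yQ'|\lesssim\varphi'\le\varphi_A'$.

Finally, if $A\lambda$ is constant, then $A\,\partial_s[\varphi(y/A)]=ay\varphi_A'$. This cancels the scaling term.
\end{proof}

\section{Small solutions with slowly decaying data}

\begin{proposition}\label{PR:f}
Let $0<\sigma<\frac12$ with $2\alpha\sigma\le\alpha^2-1$. Assume that the norms of $f_0$ and $xf_0'$ in $H^3\cap\dot H^{-\sigma}$ are at most $\epsilon$, with $\epsilon$ small. Then the solution $f$ of \eqref{eq} with $f(0)=f_0$ is global, and
\begin{gather}
\|f(t)\|_{H^{1+\alpha}}+\|f_t(t)\|\le C,\qquad\big\||f|^{2\alpha-1}f_x\big\|_{L^\infty}=o(|t|^{-1})\ \text{ as }|t|\to\infty,\label{f1}\\
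\|x(f(t)-f_0)\|_{H^1}\le C|t|.\label{f2}
\end{gather}
\end{proposition}

\begin{proof}
The mass is small, so $f$ is global and continuous with values in $H^{2+\frac\alpha2}\subset H^{1+\alpha}$. Let $\ell=\langle t\rangle^{\frac1{1+\alpha}}$. We assume on an interval around $0$ that
\begin{equation}\label{fb}
\|f\|_{L^\infty}^{2\alpha}+\ell\,\big\||f|^{2\alpha-1}f_x\big\|_{L^\infty}\le\epsilon\,\ell^{-\alpha-2\alpha\sigma},
\end{equation}
and we improve this bound.

\emph{Energy estimates.} For $c\in\{1,2\alpha+1\}$, consider the linear equation
\begin{equation}\label{lin}
z_t=\px(\Da z-c|f|^{2\alpha}z).
\end{equation}
By \eqref{fb}, $\|\px|f|^{2\alpha}\|_{L^\infty}$ is integrable in time. The $L^2$ estimates for $z$ and for $\px^{-1}z$ then show that the propagator of \eqref{lin} is uniformly bounded on $L^2$ and on $\dot H^{-1}$. By interpolation, it is uniformly bounded on $\dot H^{-\sigma}$.

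The function $f$ solves \eqref{lin} with $c=1$. The functions $f_x$, $f_t$ and $Sf=\Lambda f+(1+\alpha)tf_t$ solve it with $c=2\alpha+1$. Here $Sf\in L^\infty_{\rm loc}(L^2)$, by Lipschitz dependence applied to the rescaled solutions. Hence
$$\|f\|_{H^{1+\alpha}}+\|f_t\|+\|f\|_{\dot H^{-\sigma}}+\|Sf\|_{\dot H^{-\sigma}}\lesssim\epsilon.$$
Write $f=e^{t\px\Da}\phi$. Then $e^{t\px\Da}\Lambda\phi=Sf+(1+\alpha)t\px g(f)$, and by \eqref{fb},
$$|t|\,\|\px g(f)\|_{\dot H^{-\sigma}}\le|t|\,\|g(f)\|^\sigma\|\px g(f)\|^{1-\sigma}\lesssim\epsilon\,\ell^{\sigma-2\alpha\sigma}\le\epsilon.$$
Thus $\phi$ and $\Lambda\phi$ are $O(\epsilon)$ in $\dot H^{-\sigma}$. On a dyadic block $|\xi|\sim N$, the supremum and the total variation of $\hat\phi$ are therefore $O(\epsilon N^{\sigma-\frac12})$.

\emph{Pointwise estimates.} For $|t|\le1$, the $H^{1+\alpha}$ bound improves \eqref{fb}. For $|t|\ge1$, let $d=\max(|x|,\ell)$, and define $N_0\gtrsim\ell^{-1}$ by $|t|N_0^\alpha=d$. By van der Corput's lemma, the integral of $e^{i(x\xi+t\xi|\xi|^\alpha)}$ over any interval of the block is at most a constant times
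$$\min(N,d^{-1})\le(N/d)^{\frac12}\ \text{ if }N\ll N_0,\qquad(N/d)^{\frac12}\ \text{ if }N\sim N_0,\qquad(|t|N^\alpha)^{-1}\ \text{ if }N\gg N_0.$$
Summing over $N$ and using $dN_0\gtrsim1$, we get $|\px^jf|\lesssim\epsilon N_0^{j+\sigma}d^{-\frac12}$ for $j=0,1$. Thus
$$|f|\lesssim\epsilon|t|^{-\frac12}N_0^{\sigma-\frac\alpha2},\qquad|f|^{2\alpha-1}|f_x|\lesssim\epsilon^{2\alpha}|t|^{-\alpha}N_0^{1+2\alpha\sigma-\alpha^2}.$$
Both powers of $N_0$ are nonpositive. Since $N_0\gtrsim\ell^{-1}$, we obtain \eqref{fb} with $C\epsilon^{2\alpha}$ in place of $\epsilon$. So \eqref{fb} holds for all $t$, and \eqref{f1} follows.

\emph{Proof of \eqref{f2}.} Let $z=f-f_0$. The function
$$(xz)_x+(1+\alpha)tf_t=Sf+\tfrac12f-(xf_0)'$$
vanishes at $t=0$. It solves \eqref{lin}, for $c=2\alpha+1$, with the source $\px[\alpha g(f)+(\Da-g'(f))(xf_0)']$. This source and $f_t$ are bounded in $L^2\cap\dot H^{-1}$. Hence $\|xz-c_1(t)\|_{H^1}\lesssim|t|$ for some constant $c_1(t)$. In particular $\hat z$ has one-sided limits at $0$, with a jump proportional to $c_1(t)$. Both limits vanish because $z\in\dot H^{-1}$. So $c_1(t)=0$.
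\end{proof}

\section{Construction of global solutions of negative energy}

We prove Theorem \ref{TH1} after the change $(t,x)\mapsto(-t,-x)$. We thus look for a solution on $(-\infty,t_*]$ whose soliton lies near $-X$, where from now on $X=X(|t|)$. We extend $\mu$ as an even function. A dot denotes $d/dt$.

Let $x_1$ be large, and let $\chi_0$ be smooth, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Set
$$f_0(x)=\frac{2\alpha}{c_Q}\,\mu(x)^{1-\frac1{2\alpha}}\chi_0(x/x_1).$$
Since $\theta(1-\frac1{2\alpha})=\frac\theta{2q}>\frac12$, the functions $f_0$ and $xf_0'$ tend to $0$ in $H^3\cap L^r$ as $x_1\to\infty$, for $r<2$ close to $2$. By Sobolev embedding, we can fix $x_1$ so that Proposition \ref{PR:f} applies and
\begin{equation}\label{f0}
\|f_0\|^2\le\beta_0,\qquad E(f_0)<1.
\end{equation}
Let $f$ be the corresponding solution and $z=f-f_0$. Let $\chi=\chi(x/X)$ be a smooth cut-off, equal to $0$ for $x\le-X/2$ and to $1$ for $x\ge-X/4$. Define
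$$\tf=f_0+\chi z,\qquad\Psi=\tf_t-\px\Da\tf+\px g(\tf).$$
Then $u=\tf+v$ solves \eqref{eq} if and only if
\begin{equation}\label{v}
v_t=\px\mathcal N-\Psi,\qquad\mathcal N=\Da v-g(\tf+v)+g(\tf).
\end{equation}

\medskip\noindent\textbf{Step 1.} The bootstrap setting.
We decompose $v$ as in \eqref{dec}, with $Z=y\Lambda Q$. We set
$$\gamma=\tfrac18,\qquad h=\mu(\rho),\qquad\lambda^\alpha=h\zeta^{2\alpha},$$
the last relation being the definition of $\zeta>0$. Let $\tau(x)$ be the time at which $-X=x$, so that $\tau'=\mu$. Fix $\gamma'\in(0,\frac\gamma2)$ with $\theta(1+\gamma')\ne1$, and set
$$d=\tau(\rho)-t,\qquad\Delta=X\mu(X)^{1+\gamma'}.$$
The bootstrap estimates are
\begin{equation}\label{BS}
\|\e\|_{\Ha}^2\le h^{1+\gamma},\qquad(\zeta-1)^2\le h^\gamma,\qquad|d|\le\Delta.
\end{equation}
Let $t_n\to-\infty$. We solve \eqref{v} forward from $t_n$, with data
\begin{equation}\label{data}
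\zeta=1,\qquad\e=-(2\alpha-1)h\,Q/\|Q\|^2,\qquad|d|\le\Delta\qquad\text{at }t=t_n.
\end{equation}

\begin{proposition}\label{PR:BS}
There is $t_*<0$ such that, for all large $n$ and a suitable choice of $d(t_n)$, the solution exists and satisfies \eqref{BS} on $[t_n,t_*]$.
\end{proposition}

This is proved in Steps 2--6, where we work on an interval $[t_n,t]$, $t\le t_*$, on which \eqref{BS} holds. All estimates are uniform in $n$, and $o(\cdot)$ refers to the limit $t_*\to-\infty$. We write $B_1\lessapprox B_2$ if $B_1\le C_\epsilon h^{-\epsilon}B_2$ for all $\epsilon>0$.

Since $\Delta=o(X\mu(X))$, we have $\rho\sim-X$. Let $k=\mu'/\mu^2$. As $\dot\rho=\lambda^{-\alpha}(1+b)$, with $b$ small by \eqref{ab2} below,
\begin{equation}\label{kappa}
\kappa:=\frac{\dot h}h=k(\rho)\,\zeta^{-2\alpha}(1+b)\asymp\frac1{Xh}\asymp\frac{|\dot X|}X.
\end{equation}
By admissibility, $h=X^{-\theta+o(1)}$ and $Xh\lesssim|t|\le X^{1-\theta+o(1)}$. Since $q<\theta\le1$ and $\alpha\le2$, we get
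\begin{equation}\label{sizes}
\frac h\lambda\lesssim\kappa\lessapprox1,\qquad1\lesssim\kappa|t|\lessapprox1,\qquad\lambda^{\frac12}\lesssim h^{\frac14},\qquad\frac\lambda X\lessapprox h^{\frac32}.
\end{equation}
Write $v=Q_{\lambda,\rho}+\eta$, where $Q_{\lambda,\rho}=\lambda^{-\frac12}Q(y)$. Let $\mathcal O=\{|x-\rho|\ge X/8\}$. By \eqref{BS} and the decay of $Q$,
\begin{equation}\label{far}
\|\eta\|_{\Ha}^2\lesssim h^\gamma,\qquad\|v\|_{L^2(\mathcal O)}^2\lesssim h^{1+\gamma},\qquad\|v\|_{L^\infty(\mathcal O)}^2\lesssim h^{1+\gamma}/\lambda\lesssim1.
\end{equation}

\medskip\noindent\textbf{Step 2.} Estimates on the background.
We claim that
\begin{equation}\label{tf}
\|\tf\|_{H^{1+\alpha}}+\|\tf_t\|\lesssim1,\qquad\big\||\tf|^{2\alpha-1}\tf_x\big\|_{L^\infty(x>-X/2)}=o(\kappa),\qquad\|\Psi\|_{H^1}\lessapprox\kappa h.
\end{equation}
By \eqref{f2}, $\|z\|_{H^1(x<-X/4)}\lesssim|t|/X\lessapprox h$. With \eqref{f1}, this gives the first bound.

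On $\mathcal T=[-X/2,-X/4]$, each function $\phi\in\{f,f_0,\tf\}$ is $O(h^{1-\frac1{2\alpha}})$. Since $\kappa\gtrsim h^{1-\frac1\alpha}$, it follows that
\begin{equation}\label{trans}
|\phi|^{2\alpha-1}=o(\kappa),\qquad|\phi|^{2\alpha}\lesssim\kappa h\quad\text{on }\mathcal T,\qquad\|\phi_x\|_{L^2(\mathcal T)}\lessapprox h.
\end{equation}
Together with \eqref{f1} and $\kappa|t|\gtrsim1$, this gives the second bound.

For the third, we compute
$$\Psi=\chi_tz+[\chi,\px\Da]z-(1-\chi)\px(\Da f_0-g(f_0))+\big[\px g(\tf)-\chi\px g(f)-(1-\chi)\px g(f_0)\big].$$
The first term is $\lessapprox\kappa h$ in $H^1$. The next two are $O(1/X)=O(\kappa h)$, by \eqref{com} and because $x\px(\Da f_0-g(f_0))\in H^1$. The bracket is supported in $\mathcal T$. The bracket and its derivative are bounded by a sum of terms $|\phi|^{2\alpha}(|\phi_x|+|\phi_{xx}|)+|\phi|^{2\alpha-1}\phi_x^2$, which are $\lessapprox\kappa h$ in $L^2(\mathcal T)$ by \eqref{trans}. This proves \eqref{tf}.

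Let $H(y)=\lambda^{\frac12}\tf(\rho+\lambda y)$ be the rescaled background. For $x\le-X/2$ we have $\tf=f_0$, so that $|H|\lesssim h$ and $|H_y|\lesssim h\lambda/X$. Elsewhere $|y|\gtrsim X/\lambda$. Therefore
\begin{equation}\label{H}
c_QH(0)=2\alpha h\zeta,\qquad|H-H(0)|+|H_y|\lesssim\min\big(h^{\frac14},\,h^{\frac32}\langle y\rangle\big).
\end{equation}
Equation \eqref{eps} holds with
$$F=-\py\Theta-\lambda^{\alpha+\frac32}\Psi(\rho+\lambda y),\qquad\Theta=g(H+w)-g(H)-g(w).$$
The second term of $F$ is $O(h^2)$ in $L^2$. Also $\|\Theta\|\lesssim\|Hw\|\lesssim h+\|\e\|$. By \eqref{ab},
\begin{equation}\label{ab2}
|a|+|b|\lesssim h^{\frac{1+\gamma}2}.
\end{equation}

\medskip\noindent\textbf{Step 3.} Relative energy and mass.
Define
$$\mathcal E=\frac12\|\Dh v\|^2-\int\big[G(\tf+v)-G(\tf)-g(\tf)v\big],\qquad\mathcal M=\frac{\|v\|^2-\|Q\|^2}2=(\e,Q)+\frac12\|\e\|^2.$$
Since $g\in C^3$, we have for bounded $H$ and $w$
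\begin{align}
G(H+w)-G(H)-g(H)w&=G(w)+Hg(w)+O(H^2w^2),\label{T1}\\
g(H+w)-g(H)-g'(H)w&=g(w)+O(|H|w^2).\label{T2}
\end{align}
From \eqref{T1}, \eqref{H}, the equation of $Q$ and $E(Q)=0$,
\begin{equation}\label{Eexp}
\lambda^\alpha\mathcal E=-(\e,Q)-2\alpha h\zeta+\frac12\big((\Da-V)\e,\e\big)+O(h^{\frac54}).
\end{equation}
Let $\Sigma=g(\tf+v)-g(\tf)-g'(\tf)v$, so that $|\Sigma|\lesssim(|\tf|^{2\alpha-1}+|v|^{2\alpha-1})v^2$. By \eqref{v},
$$\dot{\mathcal E}=-(\Psi,\mathcal N)-\int\tf_t\Sigma,\qquad\dot{\mathcal M}=-(\Psi,v)-\int\tf_x\Sigma.$$

\emph{The energy.} We have $\Da Q\in L^1$ and $|g(\tf+v)-g(\tf)|\lesssim g(Q_{\lambda,\rho})+Q_{\lambda,\rho}+|\eta|$. So $\mathcal N$ is the sum of a term $O(\lambda^{\frac12-\alpha})$ in $L^1$ and of a bounded term in $H^{-1}$. By \eqref{tf}, $|(\Psi,\mathcal N)|\lessapprox\kappa\lambda^{\frac12}$. Next, $\tf_t$ is supported in $\mathcal O$, so \eqref{far} gives $|\int\tf_t\Sigma|\lesssim h\lambda^{-\frac12}\lesssim\kappa\lambda^{\frac12}$. Thus $|\dot{\mathcal E}|\lesssim\kappa h^{\frac15}$.

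By \eqref{data} and \eqref{Eexp}, $\mathcal E=-1+O(h^{\frac14})$ at time $t_n$. Since $\kappa=\dot h/h>0$, integration gives $\mathcal E=-1+O(h^{\frac15})$. Inserting this in \eqref{Eexp}, we find
\begin{equation}\label{eQ}
(\e,Q)=h(\zeta^{2\alpha}-2\alpha\zeta)+\frac12\big((\Da-V)\e,\e\big)+o(h^{1+\gamma}).
\end{equation}
In particular $(\e,Q)=O(h)$. By \eqref{coer}, the quantity $W=\mathcal M/h+2\alpha-1$ satisfies
\begin{equation}\label{W}
\begin{split}
W&=\frac{(L\e,\e)}{2h}+\zeta^{2\alpha}-2\alpha\zeta+2\alpha-1+o(h^\gamma)\\
&\ge c\Big(h^{-1}\|\e\|_{\Ha}^2+(\zeta-1)^2\Big)-o(h^\gamma).
\end{split}
\end{equation}

\emph{The mass.} First, $|(\Psi,v)|\lessapprox\kappa h(\lambda^{\frac12}+\|\e\|)\lesssim\kappa h^{\frac54}$. Second, by \eqref{far},
$$\|v\|_{L^\infty(\mathcal O)}^{2\alpha-1}\lesssim h^{(\alpha-\frac12)(1+\gamma-\frac1\alpha)}=o(h^{1-\frac1\alpha})=o(\kappa),$$
because $(\alpha-\frac12)\gamma>\frac1{16}\ge(\frac32-\alpha)(1-\frac1\alpha)$. With \eqref{tf}, this shows that the region $x>-X/2$ contributes $o(\kappa h^{1+\gamma})$ to $\int\tf_x\Sigma$.

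In the region $x\le-X/2$, we have $|f_0'(x)-f_0'(\rho)|\lesssim f_0'(\rho)\min(1,\lambda|y|/X)$. By \eqref{T2}, this region contributes
$$\lambda^{\frac12-\alpha}f_0'(\rho)\big(c_Q+O(h^{\frac12})\big)=(2\alpha-1)\zeta\dot h\,\big(1+O(h^{\frac12})\big).$$
Hence $\dot{\mathcal M}=-(2\alpha-1)\zeta\dot h+o(\kappa h^{1+\gamma})$. Using the first line of \eqref{W}, we conclude that
\begin{equation}\label{dW}
\dot W=-\kappa\Big[\zeta^{2\alpha}-\zeta+\frac{(L\e,\e)}{2h}\Big]+o(\kappa h^\gamma).
\end{equation}
The term $\zeta^{2\alpha}-\zeta$ is of first order in $\zeta-1$ and has no sign. The next step serves to remove it.

\medskip\noindent\textbf{Step 4.} The balance law.
Let $\varrho(y)=\int_0^y\Lambda Q$, which is bounded. Let $\psi=\psi(x/X)$ be a smooth cut-off, equal to $1$ for $|x+X|\le X/4$ and supported in $|x+X|<X/2$. Set
$$\mathcal J=\int v\,\varrho(y)\,\psi\,dx.$$
Then $|\mathcal J|\lesssim\lambda^{\frac12}+X^{\frac12}\|\e\|\lesssim1+\kappa^{-\frac12}$. We claim that
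\begin{equation}\label{dJ}
\lambda^{\alpha+\frac12}\dot{\mathcal J}=\alpha h(\zeta^{2\alpha}-\zeta)+\frac12\mathcal B+o(h^{1+\gamma}),\qquad\mathcal B=\alpha\|\Dh\e\|^2+\int yV'\e^2.
\end{equation}
Indeed, by \eqref{v} and the identity $\Da w+w-g(w)=L\e-R$,
\begin{align*}
\lambda^{\alpha+\frac12}\dot{\mathcal J}={}&\int(-L\e+R+\Theta-bw-ayw)\,\psi\Lambda Q\,dy\\
&+\lambda^{\alpha+\frac12}\int(v\psi_t-\mathcal N\psi_x-\Psi\psi)\,\varrho\,dx.
\end{align*}
The derivatives of $\psi$ are supported in $\mathcal O$. Moreover $\|\psi_t\|\lesssim\kappa X^{\frac12}$, $\|\varrho\psi_x\|_{H^1}\lesssim X^{-\frac12}$ and $\|v\|_{\Ha}\lesssim h^{-\frac12}$. By \eqref{far} and \eqref{tf}, the last integral is thus $\lessapprox\kappa^{\frac12}+X^{-\frac12}\lessapprox1$. So the second line is $\lessapprox h^{\frac54}$.

In the first line, we use that in the variable $y$,
$$\|(1-\psi)\Lambda Q\|_{H^1}+\|(1-\psi)y\Lambda Q\|\lesssim(\lambda/X)^{\frac12}\lessapprox h^{\frac34}.$$
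By \eqref{BS} and \eqref{ab2}, we may replace $\psi$ by $1$ in all terms other than $\Theta$, with an error $\lessapprox h^{\frac54}$. The terms in $a$ and $b$ then vanish, because $(w,\Lambda Q)=(w,y\Lambda Q)=0$. This is the reason for the choice of $Z$. Next, $-(L\e,\Lambda Q)=\alpha(\e,Q)$. Since $g''(Q)\Lambda Q=\alpha V+yV'$,
$$(R,\Lambda Q)=\frac12\int(\alpha V+yV')\e^2+O(h^{\frac32}).$$
Finally, $\Theta=Hg'(w)+O(h^2)$ on the support of $\psi$, and $(V,\Lambda Q)=(\alpha-\frac12)c_Q$. By \eqref{H},
$$(\Theta,\psi\Lambda Q)=\alpha(2\alpha-1)h\zeta+O(h^{\frac32}).$$
Adding these terms and using \eqref{eQ}, we obtain \eqref{dJ}.

\medskip\noindent\textbf{Step 5.} The virial correction.
We apply Lemma \ref{LE:vir} with a large constant $A$. We denote by $\epsilon_A$ any constant that tends to $0$ as $A\to\infty$. The terms $o(\cdot)$ may now depend on $A$.

By orthogonality, $(y\e,\Lambda Q)=0$ and $(y\e,Q')=-\frac12(\e,Q)=O(h)$. Also $(\varphi_A-y)\Lambda Q$ and $(\varphi_A-y)Q'$ tend to $0$ in $L^2$ as $A\to\infty$. Hence
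$$|(\varphi_A\e,a\Lambda Q+bQ')|\le(\epsilon_A+o(1))h^{1+\gamma}.$$
As a function of $y$ and $e=\e$, the term $\Theta$ satisfies $|\partial_e\Theta|\lesssim|H|$ and $|\py\Theta|\lesssim|H_y|(Q+|e|)+|HQ'|$. By \eqref{ibp} and \eqref{H}, $|(\varphi_A\e,F)|\lesssim A(h\|\e\|+h^{\frac14}\|\e\|^2)=o(h^{1+\gamma})$. Thus
\begin{equation}\label{dP}
P_s\le-\mathcal V_A+(\epsilon_A+o(1))h^{1+\gamma}.
\end{equation}

We do not know the sign of $\mathcal V_A$. However, the three quadratic forms in \eqref{dW}, \eqref{dJ} and \eqref{dP} combine exactly:
$$\alpha(L\e,\e)-\mathcal B+\mathcal V_A=(\alpha+1)(L\e_A,\e_A)+\alpha\int(1-\varphi_A')(1-V)\e^2+\int(\varphi_A-y)V'\e^2.$$
Here $\varphi_A'\le1$, and the functions $(1-\varphi_A')V$ and $(\varphi_A-y)V'$ tend to $0$ uniformly as $A\to\infty$. Since $L\ge0$ on $Q^\perp$, we also have
$$(L\e_A,\e_A)\ge-C|(\e_A,Q)|\,\|\e\|\ge-(Ch+\epsilon_A\|\e\|)\|\e\|.$$
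Therefore
\begin{equation}\label{pos}
\alpha(L\e,\e)-\mathcal B+\mathcal V_A\ge-(\epsilon_A+o(1))h^{1+\gamma}.
\end{equation}

\medskip\noindent\textbf{Step 6.} Proof of Proposition \ref{PR:BS}.
Let
$$\mathcal K=\frac{k(\rho)}\alpha\Big(h^{\frac1{2\alpha}}\mathcal J+\frac12h^{\frac1\alpha}P\Big).$$
Each of the two terms of $\mathcal K$ is $\lessapprox h^{\frac14}$, hence $o(h^\gamma)$. The logarithmic time derivatives of $k(\rho)$ and $h$ are $O(\kappa)$. So by \eqref{kappa},
$$\dot{\mathcal K}=\frac{\kappa}{\alpha h(1+b)}\Big(\frac{\lambda^{\alpha+\frac12}\dot{\mathcal J}}\zeta+\frac{P_s}{2\zeta^2}\Big)+o(\kappa h^\gamma).$$
Note that $|\mathcal B|+|\mathcal V_A|\lesssim h^{1+\gamma}$ and $b=o(h^\gamma)$. From \eqref{dW}, \eqref{dJ} and \eqref{dP},
$$\frac1\kappa\frac d{dt}(W+\mathcal K)\le-(1-\zeta^{-1})(\zeta^{2\alpha}-\zeta)-\frac{\alpha(L\e,\e)-\mathcal B+\mathcal V_A}{2\alpha h}+(\epsilon_A+o(1))h^\gamma.$$
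The first term on the right is nonpositive. By \eqref{pos},
$$\frac d{dt}(W+\mathcal K)\le(\epsilon_A+o(1))\,h^{\gamma-1}\dot h.$$
At time $t_n$, $W=O(h)$. Integrating and using \eqref{W}, we get
$$h^{-1}\|\e\|_{\Ha}^2+(\zeta-1)^2\le(\epsilon_A+o(1))h^\gamma\le\tfrac12h^\gamma,$$
where we first fix $A$ large and then $|t_*|$ large. The $\Ha$ norm of $u$ stays bounded under \eqref{BS}. So the regime \eqref{BS} can only be left through $|d|=\Delta$.

Now
$$\dot d=\zeta^{-2\alpha}(1+b)-1=O(h^{\frac\gamma2}),\qquad\dot\Delta=\big(\theta(1+\gamma')-1+o(1)\big)\mu(X)^{\gamma'}.$$
Thus $\dot\Delta$ has a fixed sign and $\dot d=o(|\dot\Delta|)$. If $\dot\Delta>0$, we take $d(t_n)=0$, and then $|d|<\Delta$ up to time $t_*$. If $\dot\Delta<0$, every exit is transversal. Suppose that all values $d(t_n)\in[-\Delta(t_n),\Delta(t_n)]$ lead to an exit before $t_*$. Then the sign of $d$ at the exit time is a continuous function of $d(t_n)$. It takes opposite values at the two endpoints, which is impossible. Proposition \ref{PR:BS} is proved.

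\medskip\noindent\textbf{Step 7.} Passing to the limit.
Let $u_n=\tf+v_n$ be the solutions given by Proposition \ref{PR:BS}. They are bounded in $\Ha$ on compact time intervals. We extract a weak limit of $u_n(t_*)$. By weak continuity of the flow, it generates a solution $u$ on $(-\infty,t_*]$, and $u_n(t)\rightharpoonup u(t)$ for every $t$.

For fixed $t$, the parameters $\lambda_n(t)$ and $\rho_n(t)$ converge along a subsequence. Hence $v=u-\tf$ has a decomposition \eqref{dec} which satisfies \eqref{BS} and, by \eqref{eQ},
$$(\e,Q)=-(2\alpha-1)h+o(h)\quad\text{as }t\to-\infty.$$
Since $\lambda^\alpha\sim\mu(X)$ and $\tf+\eta$ is bounded in $\Ha$, we obtain \eqref{rate}. By \eqref{Eexp}, $\mathcal E\to-1$. We have
$$E(u)=\mathcal E+E(\tf)+(\Da\tf-g(\tf),v),\qquad\|u\|^2=\|v\|^2+\|\tf\|^2+2(\tf,v).$$
As $t\to-\infty$, $v\to0$ in $L^1+L^2$, while $\tf$ and $\Da\tf-g(\tf)$ are bounded in $H^1$. Moreover $\tf-f\to0$ in $H^1$. The conservation laws for $u$ and $f$ thus give
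$$E(u)=-1+E(f_0),\qquad\|u\|^2=\|Q\|^2+\|f_0\|^2.$$
By \eqref{f0}, this is \eqref{neg}.

It remains to prove \eqref{tail}. For large $Y$, let $t_Y$ be the time at which $X=Y$, and let $\chi_Y=\chi_0^2(x/3Y)$. For $t\in[t_Y,t_*]$, split $u=u_1+u_2$ with $u_1=(1-\chi_0(3x/4Y))Q_{\lambda,\rho}$. Then $u_2$ is bounded in $\Ha$, and $u$ is bounded on the support of $\chi_Y$. The supports of $u_1$ and $\chi_Y$ are at distance at least $Y/3$. Since the kernel of $\px\Da$ is $O(|x|^{-2-\alpha})$ away from $0$, we get $\|[\chi_Y,\px\Da]u_1\|\lesssim Y^{-1-\alpha}$. By \eqref{com},
$$\Big|\frac d{dt}\int\chi_Yu^2\Big|=\Big|\big([\chi_Y,\px\Da]u,u\big)+\frac{2\alpha+1}{\alpha+1}\int\chi_Y'|u|^{2\alpha+2}\Big|\lesssim\frac1Y.$$
We integrate from $t_Y$ to $t_*$, and use \eqref{far} and $f_0^2\lesssim\mu^{1/q}$:
$$\int_{x<-6Y}u^2(t_*)\lesssim\int_Y^\infty\mu^{\frac1q}+\mu(Y)+\frac{|t_Y|}Y\lesssim Y\mu(Y)^{\frac1q}.$$
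In the last inequality, the integral is estimated using $\theta>q$. The two other terms are at most $Y^{-\theta+o(1)}$, and $1-\theta/q>-\theta$. This gives \eqref{tail} and ends the proof of Theorem \ref{TH1}.\qed

\section{Local decay for solutions close to solitons}

In this section and the next one, the linear Liouville property is assumed. We decompose a solution $u$ of \eqref{eq} itself as in \eqref{dec}, with $Z=Q'$. Thus $F=0$, and $|a|+|b|\lesssim\|\e\|_*\le\|\e_A\|$.

Uniformly in $A\ge1$, we have
$$V+|\varphi_AV'|\lesssim\langle y\rangle^{-1-\alpha},\qquad\big\|\varphi_A(\varphi_A')^{-\frac12}\langle y\rangle^{-1-\alpha}\big\|\lesssim1,\qquad|y|\sqrt{\varphi_A'}\le A.$$
The last bound gives $|a\int y\e_A^2|\lesssim A\delta\|\e_A\|^2$. By Lemma \ref{LE:vir}, if $A$ is large and $A\delta$ is small, then
\begin{equation}\label{vir2}
P_s\le-\frac12\big(\|\Dh\e_A\|^2+\|\e_A\|^2\big)+C\|\e\|_*^2,
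\end{equation}
with $C$ independent of $A$. If $A\lambda$ is constant, the same bound holds for $A(P/A)_s$ as soon as $A$ is large and $\delta$ is small.

Let $\varphi^+=\varphi+\varphi(+\infty)$. This weight is positive and bounded, and behaves like $|y|^{-\alpha}$ at $-\infty$.

\begin{proposition}\label{PR:loc}
There exist $\delta_0,C>0$ such that, if $\|\e\|_{\Ha}\le\delta_0$ on $[s_1,s_2]$, then
$$\int_{s_1}^{s_2}\|\e\|_*^2\,ds\le C\Big(\int\varphi^+\e^2(s_1)+\|\e(s_1)\|_*+\|\e(s_2)\|_*\Big).$$
\end{proposition}

\begin{proof}
Assume the contrary. Then there are solutions $\e_n$, on intervals $I_n$, such that $\delta_n=\sup_{I_n}\|\e_n\|_{\Ha}\to0$ and $B_n/\Gamma_n^2\to0$. Here $\Gamma_n^2=\int_{I_n}\|\e_n\|_*^2$, and $B_n$ is the bracket on the right-hand side.

\emph{A bound at large scales.} Conservation of mass shows that $\|\e\|^2+2(\e,Q)$ is constant. Hence
$$P=A\int\varphi^+(y/A)\e^2+2A\varphi(+\infty)(\e,Q)+\text{constant}.$$
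Since $0<\varphi^+(y/A)\lesssim A^\alpha\varphi^+(y)$, we get $P(s_1)-P(s_2)\lesssim A^{1+\alpha}B_n$. Choose $A_n\to\infty$ so slowly that $A_n\delta_n\to0$ and $A_n^{1+\alpha}B_n\le\Gamma_n^2$. Let $w_n,\tilde a_n,\tilde b_n$ be equal to $\e_n/\Gamma_n$, $a_n/\Gamma_n$, $b_n/\Gamma_n$ on $I_n$, and to $0$ elsewhere. By \eqref{vir2},
$$\int_\RR\|w_n\|_*^2\,ds=1,\qquad\int_\RR\Big(\big\|w_n\sqrt{\varphi_{A_n}'}\big\|_{\Ha}^2+\tilde a_n^2+\tilde b_n^2\Big)ds\le C.$$

Let $\mathcal Y$ be the Hilbert space with norm $\|\langle y\rangle^{-2}\cdot\|_{H^{-1}}$. By \eqref{eps},
$$\partial_sw_n=\py Lw_n+\tilde a_n\Lambda Q+\tilde b_nQ'+r_n\quad\text{on }\RR^2.$$
The remainder $r_n$ consists of the nonlinear terms and of two Dirac masses at the ends of $I_n$. The nonlinear terms satisfy $\|-\py R+a\Lambda\e+b\e_y\|_{\mathcal Y}\lesssim\delta\|\e\|_*$. The coefficients of the Dirac masses have norm $O((\delta_nB_n)^{\frac12}/\Gamma_n)$ in $\mathcal Y$. Hence $\|r_n\|_{H^{-1}(\RR,\mathcal Y)}\le e_n$ for some positive sequence $e_n\to0$.

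\emph{Selection of a frequency.} We take the Fourier transform in $s$. By Plancherel's theorem,
$$\int\Big(\big\|\hat w_n\sqrt{\varphi_{A_n}'}\big\|_{\Ha}^2+|\hat{\tilde a}_n|^2+|\hat{\tilde b}_n|^2+\frac{\|\hat r_n\|_{\mathcal Y}^2}{e_n^2\langle\omega\rangle^2}\Big)d\omega\le C\int\|\hat w_n\|_*^2\,d\omega.$$
So there is $\omega_n\in\RR$, with $\hat w_n(\omega_n)\ne0$, at which the integrands satisfy the same inequality. The complex function $U_n=\hat w_n(\omega_n)/\|\hat w_n(\omega_n)\|_*$ is orthogonal to $\Lambda Q$ and $Q'$, and
$$\big\|U_n\sqrt{\varphi_{A_n}'}\big\|_{\Ha}\le C,\qquad i\omega_nU_n=\py LU_n+c_n\Lambda Q+c_n'Q'+o(\langle\omega_n\rangle),$$
where $c_n,c_n'$ are bounded and the error is measured in $\mathcal Y$.

Along a subsequence, $U_n\to U$ in $L^2_{\rm loc}$. Since $A_n\to\infty$, we have $U\in\Ha$. For $|y|\ge y_0$, we have $\varphi'/\varphi_{A_n}'\le(y_0^{-2}+A_n^{-2})^{\frac{1+\alpha}2}$. Hence $\|U_n-U\|_*\to0$, and
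\begin{equation}\label{U}
\|U\|_*=1,\qquad(U,\Lambda Q)=(U,Q')=0.
\end{equation}
For $\phi\in C_0^\infty$ we have $|L\phi'|\lesssim\langle y\rangle^{-2-\alpha}$, so $(U_n,L\phi')\to(U,L\phi')$. Testing the equation with some $\phi$ such that $(U,\phi)\ne0$ shows that $\omega_n$ is bounded. In the limit,
$$i\omega U=\py LU+c\Lambda Q+c'Q'.$$

\emph{Conclusion.} Suppose that $\omega\ne0$. The operator $\py L$ is nilpotent on the span of $\Lambda Q$ and $Q'$. So we can add to $U$ an element of this span and obtain $\tilde U\in\Ha$ with $\py L\tilde U=i\omega\tilde U$. By the linear Liouville property, the real and imaginary parts of $e^{i\omega s}\tilde U$ are stationary. Thus $\tilde U=0$.

Suppose that $\omega=0$. Then $c\,\widehat{\Lambda Q}(\xi)/\xi$ is square integrable near $0$. As $\widehat{\Lambda Q}$ is continuous and $\widehat{\Lambda Q}(0)=-\frac12c_Q\ne0$, we get $c=0$. Hence $LU=-c'Q=\frac{c'}\alpha L\Lambda Q$.

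In both cases $U$ lies in the span of $\Lambda Q$ and $Q'$, which contradicts \eqref{U}.
\end{proof}

\section{Minimal growth and finite time blow up}

We prove Theorem \ref{TH2}. Constants may now depend on $u$. By \cite[Lemma 9]{KMR} and the uniqueness of $Q$, any function satisfying \eqref{neg} is close to $\pm Q$ in $\Ha$, up to scaling and translation, and the distance tends to $0$ with $\beta_0$. After possibly changing $u$ into $-u$, the decomposition \eqref{dec} thus holds on $[0,T)$, with $\|\e\|_{\Ha}$ as small as we wish.

\medskip\noindent\textbf{Step 1.} Proof of (i).
Expanding $\lambda^\alpha E(u_0)=E(Q+\e)$, we find
$$\lambda^\alpha|E(u_0)|+\frac12\|\Dh\e\|^2\le(\e,Q)+C\int\big(Q^{2\alpha}\e^2+|\e|^{2\alpha+2}\big).$$
The Gagliardo-Nirenberg inequality $\int|\e|^{2\alpha+2}\lesssim\|\e\|^{2\alpha}\|\Dh\e\|^2$ absorbs the last term. Hence
\begin{equation}\label{lam}
\lambda^\alpha\lesssim\|\e\|_*.
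\end{equation}
In particular $\lambda$ is bounded. Scaling and translation do not affect \eqref{crit}, so we may assume $\lambda\le1$ and $\rho(0)=0$.

The variable $s$ ranges over $[0,\infty)$. This is clear if $T=\infty$. If $T<\infty$, it follows from $\lambda\to0$ and $|\lambda_s/\lambda|\lesssim1$. Proposition \ref{PR:loc} gives $\int_0^\infty\|\e\|_*^2\,ds<\infty$. By \eqref{lam},
$$\int_0^T\lambda^{\alpha-1}dt=\int_0^\infty\lambda^{2\alpha}ds<\infty.$$
Since $\|\Dh u\|\asymp\lambda^{-\frac\alpha2}$, this is (i).

Letting $s_2\to\infty$ along a sequence on which $\|\e(s_2)\|_*\to0$, we also get
\begin{equation}\label{loc2}
\int_{s_1}^\infty\|\e\|_*^2\,ds\lesssim\int\varphi^+\e^2(s_1)+\|\e(s_1)\|_*.
\end{equation}

\medskip\noindent\textbf{Step 2.} Decay of the local norm.
Assume \eqref{crit} and, for contradiction, that $T=\infty$. Since $\dot\rho=\lambda^{-\alpha}(1+b)\ge\frac12$, we can use $\rho\in[0,\infty)$ as a time variable. We have $d\rho\asymp\lambda\,ds$. Set
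$$I(Y)=\int_{\{\rho(s)\ge Y\}}\|\e\|_*^2\,ds,\qquad\Omega(x)=\int_x^\infty u_0^2.$$

Let $x_0$ be large. Since $\lambda\le1$, the monotonicity on the right of the soliton \cite[Proposition 3(i)]{KMR} applies. With the exponent $r=\frac{1+\alpha}2$ and the speed ratio $\frac12$, it gives
$$\int_{x>\rho(t)+x_0}u^2(t)\lesssim\Omega(\rho(t)/2)+x_0^{-\alpha}.$$
(The center used in \cite{KMR} differs from ours by $O(1)$, which is absorbed by $x_0$.) Let $A=x_0/\lambda$. Splitting the line into $y<-A$, $|y|\le A$ and $y>A$, we deduce that
\begin{equation}\label{right}
\int\varphi^+\e^2\lesssim x_0^{-\alpha}+\|\e_A\|^2+\Omega(\rho/2).
\end{equation}
For this choice of $A$, the product $A\lambda$ is constant and $P/A$ is bounded. Integrating the corresponding form of \eqref{vir2} gives $\int_0^\infty A^{-1}\|\e_A\|^2ds\lesssim1$, that is,
$$\int_0^\infty\|\e_A\|^2\,d\rho\lesssim x_0.$$

We insert \eqref{right} in \eqref{loc2} and average over $\rho(s_1)\in[Y,2Y]$. For the last term of \eqref{loc2}, we use the Cauchy-Schwarz inequality and $d\rho\lesssim ds$. This yields
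$$I(2Y)\lesssim x_0^{-\alpha}+\frac{x_0}Y+\Omega(Y/2)+\Big(\frac{I(Y)}Y\Big)^{\frac12}.$$
With $x_0=Y^{\frac1{1+\alpha}}$, we obtain for large $Y$
\begin{equation}\label{rec}
I(2Y)\le\frac14I(Y)+C\,\Omega(Y/2)+CY^{-\frac\alpha{1+\alpha}}.
\end{equation}

\medskip\noindent\textbf{Step 3.} Conclusion.
Let $i_j=2^{j(1-q)}I(2^j)^q$. Since $\frac23\le q<1$, \eqref{rec} implies for large $j$
$$i_{j+1}\le\frac12i_j+C\,2^{j(1-q)}\Omega(2^{j-1})^q+C\,2^{-\frac{j}{(2\alpha-1)(1+\alpha)}}.$$
The second term on the right is summable by \eqref{crit}, because $\Omega$ is nonincreasing. Hence $\sum i_j<\infty$.

By H\"older's inequality and \eqref{lam}, the time spent by $\rho$ in $[2^j,2^{j+1}]$ is at most
$$2\int_{2^j}^{2^{j+1}}\lambda^\alpha d\rho\lesssim2^{j(1-q)}\Big(\int_{2^j}^{2^{j+1}}\lambda^{2\alpha-1}d\rho\Big)^q\lesssim i_j.$$
Therefore $\rho$ reaches $+\infty$ in finite time, which contradicts $T=\infty$. Theorem \ref{TH2} is proved.\qed

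\end{document}
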